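# Sharp decay for the Teukolsky system of spin ±2 on Reissner–Nordström spacetime: the full range $|Q|\le M$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the late-time behaviour of solutions to the generalized Teukolsky system of spin $\pm2$ on Reissner–Nordström, for smooth compactly supported data with no restriction on the angular modes. For $|Q|<M$ we prove Price's law. The solutions decay like $\tau^{-7}$ at fixed radius, and we compute the leading term from the event horizon to null infinity. We also prove an expansion which is uniform in the closed range $|Q|\le M$. Its leading term is proportional to $(\kappa/\sinh(\kappa\tau/2))^4$, where $\kappa$ is the surface gravity. Thus $\tau^{-4}$ is both the exact rate at extremality and the best rate that holds uniformly in the charge. The proof combines an explicit inverse of the Chandrasekhar transformation with resolvent estimates which survive the extremal limit.

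## 1. Introduction

The stability of charged black holes is a problem for the Einstein–Maxwell equations, in which gravitational and electromagnetic radiation are coupled already at the linear level. The basic example is the Reissner–Nordström family
$$\mathbf g=-\Upsilon dt^2+\Upsilon^{-1}dr^2+r^2g_{S^2},\qquad \Upsilon=1-\frac{2M}r+\frac{Q^2}{r^2},\qquad |Q|\le M.$$
Its gauge-invariant perturbations are known to decay outside the horizon. In this paper we find the exact rates and the leading terms for the perturbations of spin $\pm2$.

### 1.1 The Teukolsky-type equations

Giorgi [1] showed that the extreme Weyl component $\alpha$ and a mixed quantity $\mathfrak f$, built from the Maxwell field and the shear, satisfy two coupled wave equations. These form the *generalized Teukolsky system* of spin $+2$. The pair $(\underline\alpha,\underline{\mathfrak f})$ satisfies the system of spin $-2$. Extending the method of [2], she proved boundedness and pointwise decay at the rate $\tau^{-1+\delta}$ for $|Q|\ll M$.

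#### Previous works on decay and late-time tails

- **The coupled system for $|Q|<M$.** The smallness of the charge was removed in [3]. For Kerr–Newman, see the decay results [4, 5, 6] and the mode stability result [7].
- **The coupled system for $|Q|=M$.** Apetroaie [8] proved decay away from the horizon. On the horizon he proved non-decay of $\underline\alpha$ and growth of transversal derivatives. The underlying Aretakis-type conservation laws appear in [9].
- **Heuristics for the coupled system.** The tails of Moncrief's variables [10] were studied by Bičák [11] and, at extremality, by Sela [12].
- **Sharp tails for a single equation.** For scalar waves see Angelopoulos–Aretakis–Gajic [13, 14], Hintz [15] and Luk–Oh [16]. Further extremal problems are treated in [17, 18]. For the vacuum Teukolsky equation see Ma–Zhang [19] and Millet [20].
- **The extremal limit.** Near-extremal transients were described heuristically in [21]. Decay uniform in the charge was proved for the spherically symmetric Einstein–Maxwell–scalar field system in [22].

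To our knowledge, neither the sharp exterior rates nor decay uniform up to extremality had been proved for the coupled system.

### 1.2 The main result and first comments on the proof

**Theorem (rough version).** *Solutions with smooth compactly supported data decay at the following rates, which are attained for generic data.*

| | $\alpha$ | $\mathfrak f$ | $\underline{\mathfrak f}$ | $\underline\alpha$ |
|---|---|---|---|---|
| subextremal, fixed $r>r_+$ | $\tau^{-7}$ | $\tau^{-7}$ | $\tau^{-7}$ | $\tau^{-7}$ |
| subextremal, null infinity | $r^{-5}\tau^{-2}$ | $r^{-4}\tau^{-3}$ | $r^{-2}\tau^{-5}$ | $r^{-1}\tau^{-6}$ |
| extremal, fixed $r>r_+$ | $\tau^{-4}$ | $\tau^{-4}$ | $\tau^{-4}$ | $\tau^{-4}$ |
| extremal, event horizon | $\tau^{-4}$ | $\tau^{-3}$ | $\tau^{-1}$ | $1$ |

*The last two rows hold as upper bounds for all $|Q|\le M$, with constants independent of $Q/M$.*

Theorems 4.1 and 4.2 give the leading terms.

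We use several known ideas. The transformation to Regge–Wheeler form and its inversion go back, at fixed frequency, to Chandrasekhar [23]. Physical-space versions are in [1, 2, 3, 24]. Subtracting an explicit profile and then inverting time derivatives follows [13, 14, 17]. We carry this out on the resolvent, as in [15, 18], using the $r^p$ multiplier of [25].

Three ingredients are specific to the present problem.

1. We invert the transformation for the coupled pair $(\alpha,\mathfrak f)$ by local formulas and a constant-coefficient ODE in time. This loses no decay.
2. We treat the horizon and null infinity by one argument, with a weight that is uniform as $\kappa\to0$.
3. We construct an elementary near-horizon profile which is accurate for all $\kappa$ and all late times.

### 1.3 Outline of the paper

Sections 2 and 3 introduce the background and the equations, and Section 4 states the theorems. Section 5 proves a decay criterion for the Regge–Wheeler equations. Section 6 constructs the profiles, and Section 7 completes the proofs. The algebra is collected in Appendix A.

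## 2. The Reissner–Nordström spacetime

We scale so that $r_+=1$. Then
$$|Q|\le1,\qquad M=\tfrac12(1+Q^2),\qquad \kappa=\tfrac12(1-Q^2).$$
We put $x=1/r$ and denote $\partial_x$ by a prime. Define
$$\varrho=1-Q^2x,\qquad d=x\varrho,\qquad D=x^2\Upsilon=x^2(1-x)\varrho .$$
The tortoise coordinate satisfies $r_*'=-1/D$ and vanishes at $r=2$. We use
$$T=\partial_t,\qquad L=T+\partial_{r_*},\qquad \underline L=T-\partial_{r_*},\qquad N=-D^{-1}L,\qquad \underline N=D^{-1}\underline L .$$
Note that $Nx=\underline Nx=1$. All components refer to the frame $e_4=L$, $e_3=\Upsilon^{-1}\underline L$, which is regular on the horizon $\mathcal H^+$.

Data are posed on the spacelike hypersurface $\Sigma=\{\tilde t=0\}$, where $\tilde t=t+r_*-r$. They are smooth up to $\mathcal H^+$, need not vanish there, and are supported in $r\le R_0$.

Fix a smooth function $b(x)\in[-1,1]$ with $b=1$ for $x\le\frac13$ and $b=-1$ for $x\ge\frac23$. Let $\tau=t-h$, with $h=\int_0^{r_*}b\,dr_*$. As in [1], the level sets of $\tau$ are null near the horizon and near infinity. In the coordinates $(\tau,x)$,
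$$N=\partial_x-\frac{1-b}DT,\qquad \underline N=\partial_x+\frac{1+b}DT, \tag{2.1}$$
$$\underline NL=-\partial_xD\partial_x-BT+aT^2,\qquad B=2b\partial_x+b',\qquad a=\frac{1-b^2}D. \tag{2.2}$$
In the coordinates $(\tilde t,x)$ the same formulas hold with $\tilde b=\Upsilon-1$. We write $\tilde B$ and $\tilde a=r^2(2-\Upsilon)>0$ for the corresponding coefficients.

## 3. Generalized Teukolsky and Regge–Wheeler systems

### 3.1 The Teukolsky system

The unknowns are symmetric traceless 2-tensors on the spheres. In our frame, the spin $+2$ system of [1] is
$$\begin{aligned}
\Box_{\mathbf g}\alpha&=2D'\nabla_3\alpha+(-2x^2+16Mx^3-10Q^2x^4)\alpha+4Qx^2(\nabla_4\mathfrak f+D'\mathfrak f),\\
\Box_{\mathbf g}(r\mathfrak f)&=D'\nabla_3(r\mathfrak f)+(2x^2+4Mx^3-6Q^2x^4)r\mathfrak f-Qx(\nabla_3\alpha-2x\alpha).
\end{aligned}$$
We expand orthonormal-frame components in tensor harmonics of degree $\ell\ge2$, and set $\lambda=\ell(\ell+1)$ and $\mu^2=\lambda-2$. On each harmonic,
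$$\Box_{\mathbf g}(xW)=x^3\big[-L\underline NW+D'\underline NW-(\lambda-4+2Mx-2Q^2x^2)W\big].$$
Hence $A=r\alpha$ and $F=r^2\mathfrak f$ satisfy
$$\begin{aligned}
(L+D')\underline NA+(\mu^2+6Mx-4Q^2x^2)A&=-4Q\big(xLF+(xD'-2D)F\big),\\
L\underline NF+(\lambda-4Q^2x^2)F&=Q(x\underline NA-A).
\end{aligned}\tag{3.1}$$

The spin $-2$ system of [1] is the time reverse of (3.1) for $(A,F)=(r\Upsilon^2\underline\alpha,\ r^2\Upsilon\underline{\mathfrak f})$. The formulas of this section therefore apply to it after the substitutions
$$T\to-T,\qquad L\to-\underline L,\qquad N\leftrightarrow\underline N. \tag{3.2}$$

### 3.2 The Chandrasekhar transformation and its inverse

Define
$$G=\underline N^2A+8Q\underline N(xF),\qquad H=\underline NF. \tag{3.3}$$
For either spin these are smooth up to $\mathcal H^+$ and have compactly supported data.

**Proposition 3.1.** *If $(A,F)$ solves (3.1), then*
$$\big(\underline NL+\lambda-x\mathbf q+4Q^2x^2\big)\binom GH=0,\qquad \mathbf q=\begin{pmatrix}6M&4Q\mu^2\\Q&0\end{pmatrix}. \tag{3.4}$$
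*Moreover, with $K(T)=\lambda^2\mu^2-12M\lambda T-16Q^2T^2$,*
$$\begin{aligned}
K(T)A&=D^2N^2(\lambda G+8QTH),\\
K(T)F&=D\Big[\lambda\mu^2NH-Q\lambda(G-xNG)+T\big(2QNG+(8Q^2x-12M)NH-8Q^2H\big)\Big].
\end{aligned}\tag{3.5}$$
*Conversely, for any solution of (3.4), the right-hand sides of (3.5) solve (3.1), and their transform (3.3) is $K(T)(G,H)$.*

The proof is in Appendix A. The system (3.4) is invariant under (3.2).

The matrix $\mathbf q$ is symmetric in the variables $(G,2\mu H)$, with eigenvalues $q_\pm=3M\pm\sqrt{9M^2+4Q^2\mu^2}$. Each eigencomponent $Z$ thus solves Moncrief's equation
$$PZ=0,\qquad P=P_0-BT+aT^2,\qquad P_0=-\partial_xD\partial_x+U,\qquad U=\lambda-qx+4Q^2x^2, \tag{3.6}$$
with $q=q_\pm$. We call the mode $\ell=2$, $q=q_+$ *critical*. Note also that
$$K(T)=K(0)(1-\epsilon_+T)(1-\epsilon_-T),\qquad \epsilon_\pm=\frac{2q_\pm}{\lambda\mu^2}=O(1). \tag{3.7}$$

We need two static solutions, both verified by substitution. For $\ell=2$,
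$$\psi_q=r^3-\frac{Q^4}r-\frac{6M-q}4(r^2-Q^2)\qquad\text{satisfies } P_0\psi_q=0. \tag{3.8}$$
We write $\Psi$ for the matrix obtained on replacing $q$ by $\mathbf q$. For the critical mode at $|Q|=1$, where $q=8$,
$$P_0\Big(\frac{x^2(3-2x)}{(1-x)^2}\Big)=0. \tag{3.9}$$

## 4. Statements of the main theorems

Fix $0<\varepsilon<1$. The statements hold for $\tau\ge\tau_0(R_0)$. The errors are pointwise on the spheres. Their constants are proportional to a $C^m$ norm of the data, with $m=m(\varepsilon)$, and may depend on $\varepsilon$ and $R_0$.

Put $\bar\tau=\tau+2r$ and, for $|k|\le2$,
$$\Theta_k=-\tfrac16T\big(\tau^{k-3}\bar\tau^{-k-3}\big)=\frac{(3-k)+(3+k)\tau/\bar\tau}{6\,\tau^{4-k}\,\bar\tau^{3+k}} .$$

**Theorem 4.1 (Price's law).** *Let $|Q|<M$. For a solution of either spin, define the $\ell=2$ tensors*
$$\binom{\mathfrak a}{\mathfrak b}=-\frac{32M}5\int_0^1\Psi\,(\tilde aT-\tilde B)\binom GH_{\ell=2}\Big|_\Sigma\,dx ,$$
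*and set*
$$\mathcal A=\mathfrak a+\frac{2Q}r\mathfrak b,\qquad \mathcal F=-\Big(1-\frac Mr+\frac{Q^2}{r^2}\Big)\mathfrak b-\frac Q{2r}\mathfrak a .$$
*Then, uniformly in $1\le r<\infty$ and with constants depending on $Q$,*
$$\begin{aligned}
\text{spin }+2:&\quad\alpha=\Theta_2\big[\Upsilon^2\mathcal A+O(\tau^{-1+\varepsilon})\big],&\mathfrak f&=\Theta_1\big[\Upsilon\mathcal F+O(\tau^{-1+\varepsilon})\big],\\
\text{spin }-2:&\quad\underline\alpha=\Theta_{-2}\big[\mathcal A+O(\tau^{-1+\varepsilon})\big],&\underline{\mathfrak f}&=\Theta_{-1}\big[\mathcal F+O(\tau^{-1+\varepsilon})\big].
\end{aligned}$$
*For each spin, the linear map from the data to $(\mathfrak a,\mathfrak b)$ is onto.*

For the uniform statement, define
$$\varsigma=\frac2\kappa\sinh\frac{\kappa\tau}2,\qquad \vartheta=\frac{2\kappa}{1-e^{-\kappa\tau}},\qquad \xi=1-\frac1r+\vartheta,$$
with $\varsigma=\tau$ and $\vartheta=2/\tau$ when $\kappa=0$.

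**Theorem 4.2 (Uniform asymptotics).** *Let $|Q|\le M$ and $R\ge3$. For a solution of either spin, put*
$$\mathfrak h=\tfrac8{15}\,\underline N^2(G+2QH)_{\ell=2}\big|_{\Sigma\cap\mathcal H^+}.$$
*Then for $1\le r\le R$, with constants depending on $R$ but not on $Q$,*
$$\begin{aligned}
\alpha&=\frac{\mathfrak h}{r^5\varsigma^4}+O(\tau^{-5+\varepsilon}),&\xi\,\mathfrak f&=\frac{Q\mathfrak h}{2r^5\varsigma^4}+O(\tau^{-5+\varepsilon}),\\
\xi^4\underline\alpha&=\frac{\mathfrak h}{r^5\varsigma^4}+O(\tau^{-5+\varepsilon}),&\xi^3\underline{\mathfrak f}&=\frac{Q\mathfrak h}{2r^5\varsigma^4}+O(\tau^{-5+\varepsilon}).
\end{aligned}$$
*For $r\ge R$, again uniformly in $Q$,*
$$|r^5\alpha|\lesssim\tau^{-1+\varepsilon},\quad |r^4\mathfrak f|\lesssim\tau^{-2+\varepsilon},\quad |r^2\underline{\mathfrak f}|\lesssim\tau^{-4+\varepsilon},\quad |r\underline\alpha|\lesssim\tau^{-4}. \tag{4.1}$$
*For $\kappa$ zero or sufficiently small, the map from the data to $\mathfrak h$ is onto for each spin.*

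In particular,
$$\underline\alpha|_{\mathcal H^+}=\tfrac1{16}\,\mathfrak h\,e^{-2\kappa\tau}+O(\tau^{-1+\varepsilon}).$$
At $\kappa=0$ this contains the non-decay of $\underline\alpha$ found in [8]. For small $\kappa$ it shows that the effect lasts for a time of order $\kappa^{-1}$.

We do not claim that (4.1) or the number of derivatives is optimal. The expansions apply to every linearized Einstein–Maxwell field whose Teukolsky data have compact support. The surjectivity statements refer to free Teukolsky data.

### The logic of the proof

We first show that a solution of $PW=E$ decays as fast as its source, provided that finitely many static problems have no logarithmic terms. We then subtract from $Z$ a multiple of an explicit profile, chosen to cancel the first logarithm. Finally we return to the Teukolsky variables through (3.5).

## 5. Estimates for the Regge–Wheeler equations

### 5.1 Preliminaries

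We work with one harmonic at a time. Constants may grow polynomially in $\lambda$, except in Lemma 5.1 and in Steps 1–3 of Lemma 5.3, where the dependence is displayed. Each estimate uses finitely many derivatives of the source. The estimates can therefore be summed over all harmonics at the cost of finitely many angular derivatives.

**Lemma 5.1.** *On $[0,1]$ we have $\lambda/3\le\ell(\ell-1)\le U\lesssim\lambda$. The potential $V=DU$ has a single critical point in $(0,1)$, which is a maximum, and $V\lesssim\lambda/(1+r_*^2)$.*

*Proof.* Since $|Q|\le M$, we have $q\le(\ell+2)(1+Q^2)$. The function $\lambda-(\ell+2)(1+Q^2)x+4Q^2x^2$ decreases on $[0,1]$ to the value $\ell^2-2-(\ell-2)Q^2\ge\ell(\ell-1)$. Next, $U\ge2$ gives
$$(\log V)''<-3-Q^4+8Q^2/U\le0 .$$
Finally, near both endpoints $|(D^{-1/2})'|\gtrsim D^{-1}$, so $|r_*|\lesssim D^{-1/2}$. ∎

In particular $U\ge6$ for every mode other than the critical one.

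Near either end of $[0,1]$, let $z$ be the distance to that end. Let $\kappa_*=0$ at $x=0$ and $\kappa_*=2\kappa$ at $x=1$. For small $z$, uniformly in $Q$,
$$P=-\partial_zD\partial_z+U-2T\partial_z,\qquad d\simeq z+\kappa_*,\qquad D\simeq zd,\qquad \frac D{2z}\le\partial_zD\lesssim d. \tag{5.1}$$

Write $P(s)=P_0-sB+as^2$, and suppose $P(s)u=f$ with $s\in i\mathbb R$. Differentiating $k$ times gives a first-order equation for $\partial_z^{k+1}u$ with operator $D\partial_z+(k+1)\partial_zD+2s$. Hence
$$|\partial_z^{k+1}u|\lesssim D^{-k-1}\int_0^zD^k\Big(\sum_{j\le k}|\partial_z^ju|+|\partial_z^kf|\Big)dz, \tag{5.2}$$
whenever $D^{k+1}\partial_z^{k+1}u\to0$ at the end.

For $\gamma\le0$ or $\gamma\in\mathbb N$, let $\mathcal C^\gamma$ be the space of functions on $(0,1)$ such that
$$|\partial_x^kf|\lesssim d^{\min(\gamma-k-\varepsilon,\,0)}\qquad\text{for all }k\ge0,\ \varepsilon>0.$$
Then $B$ maps $\mathcal C^\gamma$ to $\mathcal C^{\gamma-1}$.

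Put $\theta=d+\langle\tau\rangle^{-1}$. Let $\mathcal S(p,n)$ consist of the smooth functions which vanish for $\tau\le-\tau_0$ and satisfy
$$|T^j\partial_x^kE|\lesssim\langle\tau\rangle^{\varepsilon-p-j}\,\theta^{-k}\,(\langle\tau\rangle\theta)^{-n-1}\qquad\text{for all }j,k\ge0,\ \varepsilon>0 .$$

We use two regimes, each with its own integer $n$.

- **(S)** $|Q|<1$ is fixed, constants may depend on $Q$, and $n=\min(\ell,4)$.
- **(U)** Constants are independent of $|Q|\le1$. Here $n=1$ for the critical mode and $n=2$ otherwise.

### 5.2 The static problem

**Lemma 5.2.** *For $-n-1<\gamma\le n$, the operator $P_0$ has a bounded inverse on $\mathcal C^\gamma$.*

*Proof.* Let $\beta\in(-n-1,n)$ and let $\delta$ be small. Choose a smooth $g(t)\in[0,1]$ with $g=1$ near $0$, $g=0$ for $t\ge\delta$, and $|t\,\partial_tg|\le\delta$. Set
$$\nu(t)=\exp\Big(-\beta\int_t^1g(t')\frac{dt'}{t'}\Big),\qquad m_\beta=\nu(x)\nu(\varrho)\simeq d^\beta .$$
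The function $m_\beta$ is constant outside $\{x\le\delta\}\cup\{\varrho\le\delta\}$. In regime (S) we take $\delta<2\kappa$, so that the second set is empty. On these two sets,
$$(Dm_\beta')'\le\big(\max(\beta^2+\beta,0)+C\delta\big)m_\beta,\qquad U\ge n(n+1)-C\delta .$$
Thus $P_0m_\beta\ge c\,m_\beta$ everywhere, with $c>0$.

If $|f|\lesssim d^\beta$, the maximum principle on an exhaustion of $(0,1)$ produces a solution of $P_0u=f$ with $|u|\lesssim d^\beta$. When $\kappa>0$, the point $x=1$ is regular singular with exponents $0,0$, so this bounded solution is smooth there.

For uniqueness, add a small multiple of $m_{\beta_1}$, with $-n-1<\beta_1<\min(\beta,0)$, to a real homogeneous solution. The sum cannot have a negative minimum in the interior. If $\kappa>0$ it cannot have one at $x=1$ either, since there $P_0u=Uu+2\kappa u'$.

If $|\partial_x^kf|\lesssim d^{\beta-k}$ for all $k$, the same holds for $u$. This follows from the rescaled ODE where $z\ge\kappa_*$, and from (5.2) where $z\le\kappa_*$. Taking $\beta=\gamma-\varepsilon$ proves the lemma for $\gamma\le0$.

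For an integer $\gamma\ge1$, we first solve away the Taylor terms of $f$ of degree less than $\gamma$, using polynomials cut off near the ends.

- At $x=0$, $P_0$ is triangular on these jets, with diagonal entries $\lambda-k(k+1)\ge2$.
- At $x=1$ this is needed only in regime (U) with $\kappa$ small, so $\gamma\le2$. Up to $O(\kappa)$ the matrix is triangular, with diagonal entries $U(1)$ and, if $\gamma=2$, $U(1)-2\ge4$.

The remainder satisfies $|\partial_x^kf|\lesssim d^{\gamma-k-\varepsilon}$, and the previous argument applies. ∎

### 5.3 The resolvent estimate

**Lemma 5.3.** *Let $s=i\sigma$ with $\sigma\in\mathbb R\setminus\{0\}$, let $u\in\mathcal C^1$, and put $f=P(s)u$. Then $u$ and $su'$ are bounded in $\mathcal C^0$ in terms of $f\in\mathcal C^0$. The constants are polynomial in $\lambda$ and $\langle\sigma\rangle$, and are independent of $Q$.*

*Proof.* For $0<\eta\le\frac14$ set
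$$\|f\|^2=\int d^{\eta-1}|f|^2dx,\qquad \mathcal E=\int d^{\eta-1}\big(d^2|u'|^2+\lambda|u|^2\big)dx .$$

*Step 1: the $r^p$ estimate at both ends.* Multiplying the equation by $-2\omega\bar u_z$, with $\omega$ real, and using (5.1) gives
$$\big(\omega(D|u_z|^2-U|u|^2)\big)_z+(D_z\omega-D\omega_z)|u_z|^2+(U\omega)_z|u|^2=-2\omega\operatorname{Re}(f\bar u_z).$$
Take $\omega=(z+\kappa_*)^\eta\lambda/U$, cut off at a small fixed value of $z$. By (5.1) the two bulk coefficients are comparable to $d^{\eta+1}$ and $\lambda d^{\eta-1}$. The boundary term at $z=0$ has the good sign. Therefore
$$\mathcal E\lesssim\|f\|^2+\mathcal E_{\rm mid},\qquad \mathcal E_{\rm mid}=\int_{\mathcal J}\big(|u'|^2+\lambda|u|^2\big)dx, \tag{5.3}$$
for a fixed compact interval $\mathcal J\subset(0,1)$.

*Step 2: small frequencies.* Let $\zeta$ be a cutoff in $d/\delta$, equal to $0$ for $d\le\delta$ and to $1$ for $d\ge2\delta$. We have
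$$\operatorname{Re}\int\zeta^2\bar uP_0u=\int D|(\zeta u)'|^2+U\zeta^2|u|^2-D\zeta'^2|u|^2 .$$
Here $D\zeta'^2$ is bounded and supported where $d\simeq\delta$. Hence, for $|\sigma|\le1$,
$$\mathcal E_{\rm mid}\lesssim(\delta^{1-\eta}+C_\delta|\sigma|)\mathcal E+\|f\|\mathcal E^{1/2}.$$
Choosing first $\delta$ and then $\sigma_0$ small, (5.3) gives $\mathcal E\lesssim\|f\|^2$ for $|\sigma|\le\sigma_0$.

*Step 3: the remaining frequencies.* Let $y=e^{-sh}u$, and denote $\partial_{r_*}$ by a dot. Then
$$-\ddot y+(V-\sigma^2)y=De^{-sh}f .$$
The right-hand side has $L^1(dr_*)$ norm $\Lambda=\int|f|dx\lesssim\|f\|$. Put $\mathfrak m=\sup(|\dot y|+|\sigma y|)$, which is finite. The imaginary part of $\int\bar uP(s)u\,dx$ gives
$$\sigma^2\big(|u(0)|^2+|u(1)|^2\big)\le\Lambda\mathfrak m .$$

The current $\mathcal Q=|\dot y|^2+(\sigma^2-V)|y|^2$ tends to $2\sigma^2|u|^2$ at each end. Its derivative is $-\dot V|y|^2$ plus a source term. Integrating from each end up to the maximum of $V$, we get $\mathcal Q\le4\Lambda\mathfrak m$ everywhere. Thus $|\dot y|^2\lesssim\Lambda\mathfrak m$ where $V\le\sigma^2$, and $|\sigma y|^2\lesssim\Lambda\mathfrak m$ where $V\le\sigma^2/2$.

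By Lemma 5.1, $\{V>\sigma^2/2\}$ is an interval of length $O(\sqrt\lambda/|\sigma|)$. So $|\sigma y|^2\lesssim\lambda\Lambda\mathfrak m$ on $\{V\le\sigma^2\}$. On the interval $\{V>\sigma^2\}$, multiplying the equation by $\bar y$ gives
$$\int|\dot y|^2dr_*\lesssim\sqrt\lambda\,\Lambda\mathfrak m/|\sigma| .$$
Hence $|\sigma y|^2\lesssim\lambda\Lambda\mathfrak m$ there too. Since $|\dot y|^2\le\mathcal Q+V|y|^2$, we conclude that $\mathfrak m\lesssim\lambda^2\Lambda$ for $|\sigma|\ge\sigma_0$. This bounds $\mathcal E_{\rm mid}$, and hence $\mathcal E$.

*Step 4: derivatives.* Sobolev embedding on intervals of length comparable to $d$ gives $|u|\lesssim d^{-\eta/2}\mathcal E^{1/2}$. As $\eta$ is arbitrarily small, induction with (5.2) bounds $u$ in $\mathcal C^0$. The bound on $su'$ is read off from the equation. ∎

We also record how the resolvent is constructed. Let $\operatorname{Re}s\ge0$, $s\ne0$ and $f\in C^\infty[0,1]$. Near each end, the Volterra equation
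$$u(z)=c+\int_0^z\frac{1-e^{-2s|r_*(z)-r_*(t)|}}{2s}\,(Uu-f)(t)\,dt$$
gives a one-parameter family of solutions of $P(s)u=f$, continuous in $s$. They are smooth up to the end. Indeed, the Taylor coefficients can be solved for recursively, because $2s+(k+1)\kappa_*\ne0$, and the remainder then vanishes to arbitrarily high order. For $\operatorname{Re}s>0$, every other solution has $\int D|u'|^2dx=\infty$.

Matching the two families is a $2\times2$ linear system. By Lemma 5.3 it is invertible for $s\in i\mathbb R\setminus\{0\}$. We denote the resulting solution by $\mathcal R(s)f\in C^\infty[0,1]$.

### 5.4 A decay criterion

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For a solution $Z$ of (3.6) with data as in Section 2, put $Y=\chi(\tilde t)Z$. Then $PY$ has compact support in $\mathbb R\times(0,1]$. For $\tau_0$ large, $Y=0$ when $\tau\le-\tau_0$ and $Y=Z$ when $\tau\ge\tau_0$.

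**Proposition 5.4.** *Let $W=Y-\Phi$ with $\Phi\in\mathcal S(2,1)$, and suppose that $E=PW\in\mathcal S(p,n)$ for an integer $p\ge3$. For $0\le j\le p-2$ define*
$$f_j=\int\frac{(-\tau)^j}{j!}E\,d\tau,\qquad u_j=P_0^{-1}(f_j+Bu_{j-1}-au_{j-2}),\qquad u_{-1}=u_{-2}=0 .$$
*Assume that $u_j\in\mathcal C^{p-1-j}$ for those $j$ with $p-1-j>n$. Then $W\in\mathcal S(p,n)$.*

*Proof.* *Step 1: the Fourier transform.* Write $\hat W(s)=\int e^{-s\tau}Wd\tau$. Since $U>0$, the $T$-energy identity bounds $\int(D|Y'|^2+U|Y|^2)dx$ uniformly in $\tau$. For $\operatorname{Re}s>0$, $\hat Y$ is therefore the solution which is smooth at both ends.

The symbol estimates in $\tau$ show that $\hat\Phi(s)$ and $\hat E(s)$ belong to $C^\infty[0,1]$ for $s\in i\mathbb R\setminus\{0\}$. Letting $\operatorname{Re}s\downarrow0$ in $\hat Y$, we obtain $\hat W=\mathcal R(s)\hat E$ on $i\mathbb R\setminus\{0\}$.

*Step 2: expansion at zero frequency.* Splitting the integral at $\tau=1/d$ shows that $f_j\in\mathcal C^{p-1-j}$. The hypothesis and Lemma 5.2 then give $u_j\in\mathcal C^{p-1-j}$ for all $j\le p-2$.

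Splitting at $\tau=1/|s|$ and integrating by parts in the tail shows that
$$\hat E-\sum_js^jf_j=O(|s|^{p-1-\varepsilon})\quad\text{in }\mathcal C^0,$$
together with all $s\partial_s$ derivatives. The function $\tilde u=\hat W-\sum_js^ju_j$ lies in $\mathcal C^1$ and satisfies
$$P(s)\tilde u=\hat E-\sum_js^jf_j+s^{p-1}(Bu_{p-2}-au_{p-3})-s^pau_{p-2}.$$
By Lemma 5.3, $\tilde u=O(|s|^{p-1-\varepsilon})$ in $\mathcal C^0$.

The same holds for $(s\partial_s)^j\tilde u$. Indeed $[P(s),s\partial_s]=sB-2as^2$, and the lemma controls this operator applied to $\tilde u$. The lemma also justifies the differentiation, through difference quotients. In the same way, $\hat W$ is Schwartz as $|s|\to\infty$.

A distribution supported at $s=0$ would add a polynomial in $\tau$, which is excluded because $W=0$ for $\tau\le-\tau_0$. Fourier inversion thus proves the case $\gamma=0$ of the statement
$$\langle\tau\rangle^{p+j-\gamma-\varepsilon}\,T^jW\ \text{ is bounded in }\mathcal C^\gamma\text{ for all }j\ge0,\ \varepsilon>0. \tag{5.4}$$

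*Step 3: improvement in the interior.* We have $P_0W=E+BTW-aT^2W$. By Lemma 5.2, (5.4) for $\gamma$ implies (5.4) for $\gamma-1$, provided $\gamma-1>-n-1$. By taking geometric means, the set of valid $\gamma$ is an interval. It therefore contains $(-n-1,0]$. This is the required estimate in the region $\langle\tau\rangle d\ge c_0$, for any fixed small $c_0>0$.

*Step 4: the region $\langle\tau\rangle d\le c_0$.* Here $2T\partial_zW=P_0W-E$. We claim that
$$|T^j\partial_z^iW|\lesssim\langle\tau\rangle^{k-p-j}d^{k-i-\varepsilon}\qquad\text{for all }i\ge k\ge0,\ j\ge0. \tag{5.5}$$
The case $k=0$ is Step 2. Suppose (5.5) holds up to $k$. Since $D\le d^2$ and $|D'|\lesssim d$, the equation gives the case $k+1$ for $j\ge1$.

For $j=0$ we integrate in $\tau$ at fixed $x$. If $k+1<p$, we integrate backwards from $\langle\tau\rangle=c_0/d$, where Step 2 gives the bound. If $k+1\ge p$, we integrate forwards from $-\tau_0$. This proves (5.5).

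Finally, integrate the bound on $T^j\partial_z^{k+1}W$ in $z$, starting from $d=c_0/\langle\tau\rangle$. This gives $|T^j\partial_z^kW|\lesssim\langle\tau\rangle^{k-p-j+\varepsilon}$, as required. ∎

## 6. The late-time profiles

### 6.1 Approximate solutions

For $\ell=2$ we define
$$\Phi_\infty=\chi(\tau-1)\,\frac{x^3\psi_q}{\tau^6(x+2/\tau)^3},\qquad \Phi_{\mathcal H}=\chi(\tau-1)\,\frac{4x^2(3-2x)}{\varsigma^4\xi^2}.$$
We will use
$$T\varsigma^{-4}=-2(\vartheta-\kappa)\varsigma^{-4},\qquad T\vartheta=\kappa\vartheta-\tfrac12\vartheta^2,\qquad \vartheta\simeq\kappa+\tau^{-1},\qquad \vartheta^j\varsigma^{-4}\lesssim\tau^{-4-j}. \tag{6.1}$$
In particular $\xi\simeq\varrho+\tau^{-1}$. Uniformly in $Q$, we have $\Phi_{\mathcal H}\in\mathcal S(2,1)$ and $\kappa\Phi_{\mathcal H}\in\mathcal S(3,1)$.

With $z=1-x$ and $\mathcal N=-z(z+2\kappa)\partial_z-2T$, the identities (6.1) give
$$\mathcal N(\varsigma^{-4}\xi^{-2})=2\varsigma^{-4}\xi^{-1},\qquad(\mathcal N+2z+2\kappa)(\varsigma^{-4}\xi^{-1})=3\varsigma^{-4}. \tag{6.2}$$

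**Lemma 6.1.** *In regime (S), $P\Phi_\infty\in\mathcal S(4,2)$. In regime (U), for the critical mode, $P\Phi_{\mathcal H}\in\mathcal S(3,1)$.*

*Proof.* It suffices to consider $\tau\ge2$. By (6.2), the model operator $P_m=\partial_z\mathcal N+2$ annihilates $\varsigma^{-4}\xi^{-2}$. Let $w=x^2(3-2x)$. Then
$$P\circ w-wP_m=\sum_{i=0}^2c_i(z,\kappa)\partial_z^i+(\text{terms containing }T).$$
The terms containing $T$ involve no $\partial_z$ near the horizon, so they contribute $O(\tau^{-5}\xi^{-2})$.

The $c_i$ are polynomials in $z$, with $c_i(z,0)=O(z^{i+1})$ and $c_i(z,\kappa)-c_i(z,0)=O(\kappa z^i)$. By (3.9), $\sum_ic_i(z,0)\partial_z^iz^{-2}=0$. Subtracting this identity evaluated at $\xi$, the remaining contribution is
$$\varsigma^{-4}\sum_i\big(c_i(z,\kappa)-c_i(\xi,0)\big)\partial_z^i\xi^{-2}=O(\vartheta\varsigma^{-4}\xi^{-2})=O(\tau^{-5}\xi^{-2}).$$
By (6.1), each further $T$ gains $\tau^{-1}$ and each $\partial_z$ costs $\xi^{-1}\lesssim\theta^{-1}$.

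For $\Phi_\infty$, the operator $-\partial_xx^2\partial_x+6-2T\partial_x$ annihilates $\tau^{-6}(x+2/\tau)^{-3}$. The same argument applies with $z=x$ and $w=x^3\psi_q$, with $x+2/\tau$ in place of $\xi$ and (3.8) in place of (3.9). The error is $O(\tau^{-7}(x+2/\tau)^{-3})$. ∎

### 6.2 The subextremal tail

For $\ell=2$ let
$$I=\int_0^1\psi_q(\tilde aT-\tilde B)Z\big|_\Sigma\,dx .$$
Since $P_0\psi_q=0$ and $D(1)=0$, Green's identity shows that this integral is the same on every slice of constant $\tilde t$, and that $I=\iint\psi_qPY\,dx\,d\tau$.

**Proposition 6.2.** *In regime (S), $Y\in\mathcal S(5,2)$ for $\ell\ge3$. For $\ell=2$, we have $Y-\frac{32}{15}MI\,T\Phi_\infty\in\mathcal S(5,2)$.*

*Proof.* We apply Proposition 5.4 with $p=5$. For $\ell\ge4$ there is nothing to check.

A bounded solution of $P_0u=0$ near $x=0$ is a multiple of the analytic Frobenius solution $x^\ell(1+O(x))$. For $\ell=3$, $f_0$ vanishes near $x=0$. So $u_0$ is smooth, which is the only condition.

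For $\ell=2$ take $W=Y-cT\Phi_\infty$. By Lemma 6.1, $E\in\mathcal S(5,2)$. Its moments are
$$f_0=\int PY\,d\tau,\qquad f_1=-\int\tau PY\,d\tau-cP_0J,\qquad J=\int\Phi_\infty\,d\tau .$$
Again $u_0$ is smooth. Green's identity gives $I=\lim_{x\to0}D(u_0'\psi_q-u_0\psi_q')$, so $u_0=\frac15Ix^2+O(x^3)$.

It remains to arrange that $u_1\in\mathcal C^3$. Near $x=0$ we have $Bu_0=2u_0'=P_0(r_*u_0)$. Thus $u_1+cJ-r_*u_0$ is a bounded homogeneous solution there, and hence is smooth. Moreover,
$$r_*=x^{-1}-2M\log x+\text{smooth},$$
$$\Big(\frac J{x^3\psi_q}\Big)''=12\int\frac{\chi(\tau-1)\,d\tau}{\tau(x\tau+2)^5}=-\frac38\log x+\text{smooth}.$$
Therefore
$$u_1=\Big(\frac{3c}{16}-\frac{2MI}5\Big)x^2\log x\quad\bmod\mathcal C^3,$$
and $c=\frac{32}{15}MI$ removes the logarithm. ∎

For $\tau\ge2$ we have $T\Phi_\infty=-6\psi_q\Theta_0$. Recombining the eigencomponents and summing over the harmonics, we obtain for $\tau\ge\tau_0$
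$$\binom GH=2\,\Theta_0\,\Psi\binom{\mathfrak a}{\mathfrak b}\quad\bmod\mathcal S(5,2). \tag{6.3}$$

### 6.3 The uniform tail

We normalize the critical eigencomponent as $Z=(q_+G+16QH)/(q_+-q_-)$. It contributes $Z\cdot(1,Q/q_+)$ to $(G,H)$. Since $q_+=8+O(\kappa)$ and $q_-=-2+O(\kappa)$,
$$Z''|_{\Sigma\cap\mathcal H^+}=\tfrac32\mathfrak h+O(\kappa).$$

**Proposition 6.3.** *In regime (U), $Y-\mathfrak h\Phi_{\mathcal H}\in\mathcal S(3,1)$ for the critical mode, and $Y\in\mathcal S(3,1)$ for all other modes.*

*Proof.* We apply Proposition 5.4 with $p=3$. For the non-critical modes $n=2$, and there is nothing to check.

For the critical mode take $W=Y-\mathfrak h\Phi_{\mathcal H}$. We know that $f_0\in\mathcal C^2$ and $u_0\in\mathcal C^1$, and we must show that $u_0\in\mathcal C^2$. Near $x=0$, the function $u_0+\mathfrak h\int\Phi_{\mathcal H}d\tau$ is a bounded homogeneous solution. So $u_0$ is smooth there, with uniform bounds.

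At $x=1$ and $\kappa=0$, both $U'$ and $U-D''$ vanish. Both are therefore $O(\varrho)$. Consequently, for any smooth function $X$,
$$(PX)'=2(T+2\kappa)X''+O(\kappa)\big(|X|+|X'|\big)\qquad\text{on }\mathcal H^+. \tag{6.4}$$
Applying this to $Z$ and to $Y$ on a bounded time interval gives
$$\int(PY)'|_{\mathcal H^+}\,d\tau=3\mathfrak h+O(\kappa).$$

On $\mathcal H^+$, for $\tau\ge2$,
$$\Phi_{\mathcal H}''=\tfrac32e^{-2\kappa\tau}+O(|\Phi_{\mathcal H}|),\qquad|\Phi_{\mathcal H}|+|\Phi_{\mathcal H}'|\lesssim\tau^{-1}e^{-\kappa\tau}.$$
So (6.4) gives $\int(P\Phi_{\mathcal H})'|_{\mathcal H^+}d\tau=3+O(\kappa^{1-\varepsilon})$. The value $3$ comes from the boundary term at $\tau=\infty$ if $\kappa=0$, and from $4\kappa\int\Phi_{\mathcal H}''d\tau$ if $\kappa>0$.

Thus $f_0'(1)=O(\kappa^{1-\varepsilon})$. Since $f_0\in\mathcal C^2$, it follows that $f_0'=O(\varrho^{1-\varepsilon})$ near the horizon. Differentiating $P_0u_0=f_0$, we find
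$$(D^2u_0'')'=D\big[(U-D'')u_0'+U'u_0-f_0'\big]=O(D\varrho^{1-\varepsilon}).$$
Integration from $x=1$ gives $u_0''=O(\varrho^{-\varepsilon})$. The higher derivatives follow from (5.2). ∎

Since $\kappa\Phi_{\mathcal H}\in\mathcal S(3,1)$, we conclude that for $\tau\ge\tau_0$, uniformly in $Q$,
$$\binom GH=\mathfrak h\,\Phi_{\mathcal H}\binom1{Q/8}\quad\bmod\mathcal S(3,1). \tag{6.5}$$

## 7. Proof of the main theorems

We write $(\varphi_2,\varphi_1,\varphi_{-1},\varphi_{-2})=(\alpha,\mathfrak f,\underline{\mathfrak f},\underline\alpha)$ and treat both spins together.

### 7.1 Inversion of $K$

By (3.5), $g_k=K(\pm T)\varphi_k/K(0)$ is an explicit expression in $G$ and $H$, where $\pm$ is the sign of the spin.

**Lemma 7.1.** *Let $\mathfrak w$ be a finite sum of products of powers of $x$, $\theta$ and $\langle\tau\rangle$. If $|T^jg_k|\lesssim\langle\tau\rangle^{-j}\mathfrak w$ for all $j$, then $\varphi_k=g_k+O(\tau^{-1}\mathfrak w)$.*

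*Proof.* By Section 6, $G$ and $H$ are bounded. Integrating (3.3) from $\Sigma$ along null rays, on which $x$ varies by at most $1$, shows that $A$ and $F$ are bounded. The same holds for their $T$-derivatives.

By (3.7), it remains to solve twice, at fixed $x\in(0,1)$, an equation $(1-\epsilon T)\varphi=g$ with $\varphi$ bounded. The case $\epsilon=0$ is trivial.

- If $\epsilon>0$, boundedness forces $\varphi(\tau)=\int_\tau^\infty\epsilon^{-1}e^{(\tau-\tau')/\epsilon}g(\tau')\,d\tau'$.
- If $\epsilon<0$, we integrate forwards. For $r\ge R_0+1$ we start at $-\tau_0$, where the solution, extended by zero, vanishes. For $r\le R_0+1$ we start at $\tau_0$. The initial term is then controlled by local well-posedness and decays exponentially.

These kernels have mass at most one and length scale $|\epsilon|\lesssim1$. Also $\mathfrak w(\tau',x)\lesssim\langle\tau-\tau'\rangle^C\mathfrak w(\tau,x)$. Hence $|T^j\varphi_k|\lesssim\langle\tau\rangle^{-j}\mathfrak w$, and this extends to $x=1$ by continuity. Finally, $\varphi_k-g_k$ is a combination of $T\varphi_k$ and $T^2\varphi_k$. ∎

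The terms of (3.5) with an explicit $T$ also gain a factor $\tau^{-1}$. For $\ell=2$ we have $\lambda\mu^2=24$, so up to such errors
$$\alpha=\frac{xD^2}{24}N^2G,\qquad\mathfrak f=\frac{x^2D}{24}\big[4NH-Q(G-xNG)\big], \tag{7.1}$$
$$\underline\alpha=\frac{x^5}{24}\underline N^2G,\qquad\underline{\mathfrak f}=\frac{x^4}{24}\big[4\underline NH-Q(G-x\underline NG)\big]. \tag{7.2}$$

By (2.1), these operators act on the classes $\mathcal S(p,n)$ as follows.

- For $r\ge3$, each $N$ costs a factor $\theta^{-1}$ and each $\underline N$ costs $\theta/x^2$.
- For bounded $r$, each $\underline N$ costs $\theta^{-1}$. The operator $DN$ gains $\theta$, and $D^2N^2=(DN)^2-D'(DN)$ gains $\theta^2$.

### 7.2 Proof of the expansion in Theorem 4.1

For $r\ge3$ we have $\theta\simeq x\bar\tau/\tau$, and for bounded $r$ we have $\theta\simeq1$. The rules above show that the remainder in (6.3) contributes $O(\tau^{-1+\varepsilon}\Theta_k)$ to $\varphi_k$.

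Consider the main term for $r\ge3$. There $N=\partial_x$, and $\underline N$ may be replaced by $\partial_x+2r^2T$ with a relative error $O(\tau^{-1})$. For $k=1,2$,
$$\partial_x^k(x^{-3}\Theta_0)=(\partial_x^kx^{-3})\Theta_k,\qquad(\partial_x+2r^2T)^k(x^{-3}\Theta_0)=(\partial_x^kx^{-3})\Theta_{-k}.$$
The matrix $x^3\Psi$ is polynomial in $x$. Also, for $k$ of either sign and $j$ between $0$ and $k$,
$$x^{|k-j|}(\Theta_j-\Theta_k)=O(\tau^{-1}\Theta_k).$$
By the Leibniz rule, the leading term of $\varphi_k$ is therefore $\Theta_k$ times the value of (7.1) or (7.2) on the static solution $2\Psi(\mathfrak a,\mathfrak b)$. The same is true for bounded $r$, where every $\Theta_k$ equals $\tau^{-7}+O(\tau^{-8})$.

This static solution is
$$G=2\mathfrak a\Big(r^3-\frac{Q^4}r\Big)+8Q\mathfrak b(r^2-Q^2),\qquad H=2\mathfrak b\Big(r^3-\frac{Q^4}r\Big)+\frac{Q\mathfrak a-6M\mathfrak b}2(r^2-Q^2).$$
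It satisfies $x^5G''=24\mathcal A$ and $x^4[4H'-Q(G-xG')]=24\mathcal F$. This gives the four formulas.

### 7.3 Proof of the expansion in Theorem 4.2

For $r\ge R$, the rules of Section 7.1 applied to (6.5) give (4.1). For $r\le R$ we have $\theta\simeq\xi$, so the remainder in (6.5) contributes $O(\tau^{-5+\varepsilon}\xi^{k-2})$ to $\varphi_k$.

Insert the main term of (6.5) into (7.1) and (7.2). Near the horizon, (6.1) shows that the result is $\mathfrak h\varsigma^{-4}$ (times $Q$ if $k=\pm1$) multiplied by a polynomial in $(z,\vartheta,\kappa)$ and divided by a power of $\xi$. Its homogeneous parts have degree at least $k-2$.

The part of degree $k-2$ depends on $\xi$ alone. This follows from (6.2) for $k>0$ and is immediate for $k<0$. The other parts change by $O(\vartheta\xi^{k-2})$ when $(z,\vartheta,\kappa)$ is replaced by $(\xi,0,0)$. Away from the horizon the same replacement is allowed, since there every term containing $T$ is $O(\tau^{-5})$.

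As $\vartheta\varsigma^{-4}\lesssim\tau^{-5}$, it suffices to evaluate (7.1) and (7.2) at $\kappa=0$ on the static pair
$$G=\frac{4x^2(3-2x)}{z^2},\qquad H=\frac Q8G,$$
and then to replace $z$ by $\xi$. For this pair,
$$G''=24z^{-4},\qquad4H'-Q(G-xG')=12Qxz^{-3}.$$
With $D=x^2z^2$, the four components are
$$x^5,\qquad\tfrac Q2x^5z^{-1},\qquad\tfrac Q2x^5z^{-3},\qquad x^5z^{-4}.$$
Since $(1-\xi)^5=x^5+O(\vartheta)$, the expansion follows.

### 7.4 Sharpness

For solutions of (3.4), the integral defining $(\mathfrak a,\mathfrak b)$ takes every value. To see this, take $Z|_\Sigma=0$ in each eigencomponent, and let $TZ|_\Sigma$ be $\psi_q$ times a bump function. The integral is conserved, so it vanishes on $T(G,H)$.

By Proposition 3.1, the right-hand sides of (3.5) form a Teukolsky solution whose transform is $K(\pm T)(G,H)$. This solution is smooth at $\mathcal H^+$ and has compactly supported data. Its coefficients are $K(0)(\mathfrak a,\mathfrak b)$, which proves surjectivity.

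At $\kappa=0$, $\mathfrak h$ can be prescribed freely for (3.4), and it is conserved by (6.4). The same argument applies. Since $\mathfrak h$ is a finite jet of the data with coefficients continuous in $Q$, surjectivity persists for small $\kappa$. This completes the proofs of Theorems 4.1 and 4.2. ∎

## Appendix A. Derivation of the Regge–Wheeler system and of the inverse

Set
$$X_0=A-x\underline NA-4Qx^2F,\qquad X_1=\underline NA+8QxF .$$
Then
$$A=X_0+xX_1-4Qx^2F,\qquad\underline NX_0=-xG+4Qx^2H,\qquad\underline NX_1=G .$$
Define
$$S_1=QX_0+\lambda F,\qquad S_2=6MX_0+\lambda X_1-8QTF,\qquad S_3=\mu^2X_0+2TX_1 .$$
Using $L=2T-D\underline N$ and $D'=2x-6Mx^2+4Q^2x^3$, the system (3.1) becomes
$$S_3+xS_2-4Qx^2S_1=D(G-4QxH),\qquad S_1=-LH. \tag{A.1}$$

**The Regge–Wheeler system.** From the definitions,
$$\begin{aligned}
\underline NS_1&=-QxG+(\lambda+4Q^2x^2)H,\\
\underline NS_2&=(\lambda-6Mx)G+24MQx^2H-8QTH,\\
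\underline NS_3&=(2T-\mu^2x)G+4Q\mu^2x^2H .
\end{aligned}$$
The first line and $S_1=-LH$ give the equation for $H$. The three lines also imply
$$\underline NS_3+x\underline NS_2-4Qx^2\underline NS_1=(2T+D')(G-4QxH).$$
Applying $\underline N$ to the first equation of (A.1) therefore gives
$$S_2-8QxS_1=-L(G-4QxH). \tag{A.2}$$
Applying $\underline N$ once more,
$$\begin{aligned}
-\underline NLG&=(\lambda-6Mx)G+24MQx^2H-4Qx\underline NS_1+4QD'H\\
&=(\lambda-6Mx+4Q^2x^2)G-4Q\mu^2xH .
\end{aligned}$$
This proves (3.4).

**The inverse.** By (A.1) and (A.2),
$$S_1=D\,NH,\qquad S_2=D(NG+4QxNH-4QH),\qquad S_3=D(G-xNG).$$
The definitions of the $S_i$ form a linear system for $(X_0,X_1,F)$ whose coefficients are polynomials in $T$. Elimination gives
$$\begin{aligned}
K(T)X_0&=\lambda^2S_3-2\lambda TS_2-16QT^2S_1,\\
K(T)X_1&=\lambda\mu^2S_2-(6M\lambda+8Q^2T)S_3+8Q\mu^2TS_1,\\
K(T)F&=(\lambda\mu^2-12MT)S_1+2QTS_2-Q\lambda S_3 .
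\end{aligned}$$
The last line is the formula for $F$.

Let $(W_G,W_H)=(\lambda-x\mathbf q+4Q^2x^2)(G,H)$. Collecting powers of $T$ in $K(T)(X_0+xX_1-4Qx^2F)$, we get
$$D^{-1}K(T)A=\lambda(W_G-D'NG)-2\lambda TNG+8QT(W_H-D'NH)-16QT^2NH .$$
By (3.4), $W_G=(2T+D')NG+DN^2G$, and likewise for $H$. The right-hand side thus equals $DN^2(\lambda G+8QTH)$, which proves (3.5).

**The converse.** Fix $s$ with $K(s)\ne0$. For each of (3.1) and (3.4), the solutions proportional to $e^{st}$ form a four-dimensional space. By (3.5), the map (3.3) between these spaces is injective, hence bijective. This proves the converse for such solutions.

After eliminating second and higher radial derivatives with (3.4), each required identity is a linear relation among $G$, $H$, $\partial_{r_*}G$ and $\partial_{r_*}H$, with coefficients polynomial in $T$. These coefficients vanish at every such $s$, so they vanish identically. ∎
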